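# The Bloch–Kato conjecture in analytic rank zero for symplectic Galois representations at ordinary primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Pi$ be a regular algebraic cuspidal representation of $\mathrm{GL}_{2r}$ of symplectic type over a totally real field. Let $p$ be an ordinary prime at which its Galois representation has large image. We prove that the dimension of the Bloch–Kato Selmer group is at most the order of vanishing of the $p$-adic $L$-function. In particular, the Selmer group vanishes if $L(\frac12,\Pi)\neq0$. This applies to all odd symmetric powers of non-CM modular elliptic curves and newforms, and proves a conjecture of Peng at ordinary primes. The proof uses neither Euler systems nor algebraic cycles: it obtains an upper bound from Eisenstein congruences.

## 1. Introduction

Let $F$ be totally real. Let $\Pi$ be a regular algebraic cuspidal representation of $\mathrm{GL}_{2r}(\mathbb A_F)$ that is *symplectic*, meaning that $L(s,\Pi,\wedge^2)$ has a pole at $s=1$. Fix a prime $p$ and an identification $\mathbb C=\overline{\mathbb Q}_p$. Let $(\rho,V)$ be the representation of $G_F$ with $L(V,s)=L(s+\frac12,\Pi)$. Then $V\cong V^*(1)$. The cyclotomic character $\epsilon$ has Hodge–Tate weight $1$. We assume:

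* **(H1)** $p>2r+2$, and $p$ is unramified in $F$.
* **(H2)** For each $v\mid p$, $\Pi_v$ is unramified and $V$ has a $G_{F_v}$-stable subspace $V_v^+$ of dimension $r$ with positive Hodge–Tate weights.
* **(H3)** In some basis of a stable lattice, $\rho(G_F)\supset\mathrm{Sym}^{2r-1}\mathrm{SL}_2(\mathbb Z_p)$.

Dimitrov, Januszewski and Raghuram [DJR] attach a measure $\mu_\Pi$ to $\Pi$. Put $L_p(a)=\int\epsilon^a\,d\mu_\Pi$ for $a\in\mathbb Z$. On each class modulo $p-1$ this is a $p$-adic analytic function of $a$. If $\frac12+j$ is critical, $L_p(j)$ is a nonzero multiple of $L(\frac12+j,\Pi)$ by [BDW, Theorem A]. The factor at $p$ there is nonzero because $\Pi$ is tempered.

For a twist $U$ of $V$, and a large finite set $S$ of places, put
$$\mathrm{Sel}(U)=\ker\Big(H^1(G_{F,S},U)\to\prod_{v\mid p}H^1(F_v,U/U_v^+)\Big).$$

**Theorem A.** *Assume (H1)–(H3). Let $j\in\mathbb Z$ satisfy $H^0(F_v,V(\pm j))=0$ for all finite $v\nmid p$. Then*
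$$\dim\mathrm{Sel}(V(j))=\dim\mathrm{Sel}(V(-j))\le\operatorname{ord}_{a=j}L_p(a).$$

By purity, the condition on $j$ holds for $j=0$, and for all $j$ if $\Pi$ has level one. For critical $j$ satisfying it, $\mathrm{Sel}(V(j))$ is the Bloch–Kato group $H^1_f(F,V(j))$.

**Corollary B.** *Under (H1)–(H3), $\dim H^1_f(F,V)\le\operatorname{ord}_{a=0}L_p(a)$. In particular,*
$$L(\tfrac12,\Pi)\ne0\ \Longrightarrow\ H^1_f(F,V)=0 .$$

**Corollary C.** *Let $A$ be a modular elliptic curve without complex multiplication over a totally real field $F$, and let $r\ge1$. If $L(r,\mathrm{Sym}^{2r-1}A)\neq0$, then*
$$H^1_f\big(F,\mathrm{Sym}^{2r-1}H^1(A_{\overline F},\mathbb Q_p)(r)\big)=0$$
*for every $p$ larger than an effective constant such that $A$ is ordinary at all $v\mid p$. Likewise, for a non-CM newform over $\mathbb Q$ of trivial character and any even weight, Corollary B applies to every odd symmetric power at all large ordinary primes.*

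Indeed, these symmetric powers are cuspidal [NT] and symplectic. Hypothesis (H3) holds for large $p$ by theorems of Serre and Ribet, effectively so for elliptic curves [Lo].

### Previous results

For $r=1$, the rank-zero statement is due to Kolyvagin and Kato [Ka] over $\mathbb Q$, and to Zhang, Longo and Nekovář [Ne] over totally real fields. The inequality over $\mathbb Q$ is Kato's. For $r=2$ and $F=\mathbb Q$ there are theorems of Loeffler–Zerbes [LZ], Wang [Wa] and Sweeting [Sw], under various hypotheses.

In arbitrary dimension, Liu–Tian–Xiao–Zhang–Zhu [LTXZZ] and Peng [Pe] treat conjugate self-dual representations of minimal weight over CM fields. Peng's theorem gives $H^1_f(F,V)=0$ only if a suitable CM quadratic twist of $L(\frac12,\Pi)$ is also nonzero. The existence of such a twist is open, and for $r>1$ his theorem also needs $F\ne\mathbb Q$. He states the elliptic curve case of Corollary C, for all large $p$, as a conjecture [Pe, §1.2], and announces an approach to it over $\mathbb Q$ through orthogonal Shimura varieties.

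Theorem A holds in every even dimension and every regular weight, over every totally real field, and for every order of vanishing. It needs no auxiliary nonvanishing hypothesis. We do not treat non-ordinary primes or the reverse inequality.

### The method

Suppose the Selmer group has dimension $d$. We deform by characters ramified at $d$ auxiliary primes whose Euler factors vanish. These trivial zeros force the deformed $L$-function to have zeros, whose slope is bounded in terms of $1/L_p$. At each such zero an Eisenstein congruence produces a cohomology class. Global duality shows that a class can exist only where the slope is large. Hence $L_p$ is small.

Several ideas are borrowed. The lattice construction is Ribet's, as developed by Wiles, Skinner–Urban and Bellaïche–Chenevier. Detecting denominators of Eisenstein series by periods goes back to Harder, and Fourier–Jacobi coefficients were used in Eisenstein congruences by Hsieh and Wan. The density argument in §4.3 is of Burger–Sarnak type, as in [Pe]. Limits of primes come from Taylor–Wiles patching, in the ultrafilter form of Scholze and Sweeting. Tame variables appear in work of Mazur–Tate, Wake and Kriz–Nordentoft. They are combined with congruences in the $p$-converse theorem announced by OpenAI (see [BT]), which concerns the opposite implication.

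We use the existence, purity and local–global compatibility of polarized automorphic Galois representations [CH, Ca]. Like [Pe], we use the endoscopic classification for unitary groups [Mo], and so inherit its dependence on the twisted weighted fundamental lemma.

## 2. Set-up

We write $|\cdot|$ for the $p$-adic absolute value. The words *bounded* and *integral* refer to it. We write $\|\cdot\|$ for the idele norm and $\mathrm{Fr}_v$ for geometric Frobenius. The ring $\mathcal O$ is the ring of integers of a finite extension of $\mathbb Q_p$, enlarged as needed.

Fix the following data.

* A CM quadratic extension $K/F$ with character $\eta$. It is split at $p$ and wherever $\Pi$ ramifies, and is ramified at some finite place. Put $G_n=\mathrm U(n,n)$.
* A Hecke character $\xi$ of $K$ extending $\eta$, of infinity type $z/\sqrt{z\bar z}$.
* A place $v_0\nmid p$, split in $K$, where $\Pi$ and $\xi$ are unramified. Put $\Sigma=\{v\mid p\infty\}\cup\{v_0\}$.
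* A neat principal congruence level $\mathfrak n$, prime to $pv_0$, at which $\mu_\Pi$ is constructed.

Let $S$ be a finite set of finite places containing those dividing $2pv_0\mathfrak n$ and those where $K/\mathbb Q$ or $\xi$ ramifies. Take $S$ so large that $\mathcal O_{F,S}$ is principal, $S\not\subset\Sigma$, and
$$G_r(F)\,G_r(F_{S\setminus\Sigma})\prod_{v\notin S,\ v\nmid\infty}G_r(\mathcal O_v)\ \text{ is dense in }G_r(\mathbb A_F).\tag{2.1}$$
Strong approximation reduces (2.1) to $\mathrm U(1)$. There we must kill all automorphic characters unramified outside $\Sigma$. One totally split place kills those of infinite order. The rest form an Artinian group, so finitely many more places suffice.

For $U=V(\pm j)\eta^i$, our hypothesis and purity give $H^1(F_v,U)=0$ for $v\nmid p$, and $H^0(F_v,U/U_v^+)=0$ for $v\mid p$. Complex conjugations have trace zero on $V$. So the Greenberg–Wiles formula gives $\dim\mathrm{Sel}(U)=\dim\mathrm{Sel}(U^*(1))$.

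Put $d=\dim\mathrm{Sel}(V(-j))$. We may assume $d\geq1$. It suffices to find $C$ such that
$$|L_p(a)|\le C\,|a-j|^d\tag{2.2}$$
for all integers $a>\max(j,2r+2)$ that are congruent to $j$ modulo $p-1$ and $p$-adically close to $j$.

**Lemma 2.1.** *Let $W$ be a Hodge–Tate representation of a $p$-adic field. Let $W^+$ be an $n$-dimensional subrepresentation whose weights exceed those of $W/W^+$. Then for some $g$ in inertia, $\det(g|W^+)$ is a simple eigenvalue of $g$ on $\wedge^nW$.*

*Proof.* The condition is Zariski open and holds for a generic value of the Hodge–Tate cocharacter. By Sen's theorem, that cocharacter lies in the Zariski closure of the image of inertia. ∎

**Lemma 2.2.** *Given a family of linear forms over $\mathcal O$ in finitely many variables, there is $C$ with the following property. Any vector over $\overline{\mathbb Q}_p$ at which all the forms have size at most $\varepsilon$ is within $C\varepsilon$ of a common zero.*

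This follows from elementary divisors. It applies to Selmer cocycles on a topologically finitely generated group. The unknowns are the values on generators, together with vectors in $U/U_v^+$ that trivialize the cocycle at each $v\mid p$.

**Tame $L$-elements.** For a finite set $Q$ of primes outside $S$, with residue fields $k_q$, put
$$C_Q=\Big(\prod_{q\in Q}k_q^\times\Big)\Big/\mathcal O_{F,S}^\times .$$
This is a quotient of the idele class group, and its characters are trivial at all places in $S$ and at infinity. For a representation $W$ of $G_{F,S}$ whose Euler product converges absolutely at $0$, put
$$\theta_Q(W)=\prod_{v\notin S\cup Q}\det\big(1-[v]\mathrm{Fr}_v\mid W\big)^{-1}\in\mathbb C[C_Q]^\times .$$
We say that $\theta(W)$ is *bounded* if the coefficients of $\theta_Q(W)$ are bounded independently of $Q$.

For example, $\theta(\epsilon^{2a})$ is bounded for $a\ge1$. Indeed, Fourier transforms at primes in $Q$ preserve integrality. So the functional equation expresses its coefficients, up to one constant, as integral combinations of partial zeta values at $1-2a$ of conductor prime to $p$. These are bounded by [DR].

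## 3. Moving to high weight

Let $Y$ be the locally symmetric space of $\mathrm{GL}_{2r}/F$ of level $\mathfrak n$ and of parahoric level of type $(r,r)$ at $p$. Let $\mathcal V_k$ be the integral coefficient system whose weight is that of $\Pi$ plus $k(1^r,(-1)^r)$. Let $H_k$ be the ordinary part of $H^t_c(Y,\mathcal V_k)$, localized at $\bar\rho$. Here $t=[F:\mathbb Q](r^2+r-1)$ is the top cuspidal degree.

Since $\bar\rho$ is absolutely irreducible, the localized rational cohomology is cuspidal in all degrees, by Franke's theorem and [HLTT]. The construction of [DJR, §2] attaches an integral measure $\mu_\phi$ to each $\phi\in H_k$. Put $\mathrm{ev}(\phi)=\int\epsilon^a d\mu_\phi$. We use two properties.

**(a)** If $(p-1)p^m\mid k$, the ordinary cohomology groups of $\mathcal V_k/p^m$ and $\mathcal V_0/p^m$ are isomorphic. The isomorphism respects Hecke operators away from $p$, and respects $\mathrm{ev}$ modulo $p^m$.

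This is Hida's independence of weight [Hi]. Modulo $p^m$, the normalized action of $\mathrm{diag}(p^m1_r,1_r)$ is the projection to the extreme representation of the Levi subgroup. That representation is independent of $k$ modulo $p^m$. Both $U_p^m$ and the evaluation maps of level $p^m$ factor through this projection.

**(b)** Let $\phi$ belong to a cuspidal $\Pi'$ for which $a+\frac12$ is critical. Then $\mathrm{ev}(\phi)$ is the pairing of $U_p^{-1}\phi$ with an integral cycle for $H=\mathrm{GL}_r\times\mathrm{GL}_r$. It equals the $H$-period against $\|\det h_1/\det h_2\|^a$ of a form $\varphi\in\Pi'$ that is spherical outside $S$. By [FJ], this period vanishes unless $\Pi'$ is symplectic. In that case it unfolds to Shalika zeta integrals for $L(a+\frac12,\Pi')$.

**Lemma 3.1.** *In (b), suppose $\Pi'$ is symplectic with Galois representation $V'$. Then for every $Q$,*
$$\mathrm{ev}(\phi)\,\theta_Q(V'(a))/\theta_\emptyset(V'(a))\in\mathcal O[C_Q].$$

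*Proof.* Let $\psi$ be the standard additive character. For $q\in Q$ with uniformizer $\varpi$, and $x\in M_r(k_q)$, put
$$f_q(x)=(Nq)^{-r^2}\sum_{g\in\mathrm{GL}_r(k_q)}[\det g]^{-1}\psi_q(-\operatorname{tr}gx/\varpi),\qquad f=\prod_qf_q .$$
The Frobenius automorphism of $\mathbb Q_p^{\rm ur}$ sends $f(x)$ to $f(px)=[p^r]f(x)$. Since $p$ is an $S$-unit, $[p^r]=1$. So $f$ takes values in $\mathbb Z_p[C_Q]$.

Integrate $\sum_xf(x)\,\varphi\big(h\left(\begin{smallmatrix}1&x/\varpi\\0&1\end{smallmatrix}\right)\big)[\det h_1/\det h_2]$ in place of $\varphi(h)$. The summand is invariant under the diagonal action of $\prod_qH(\mathcal O_q)$ on pairs $(h,x)$. So the result is the pairing of $U_p^{-1}\phi$ with a finite cover of the cycle, whose components are weighted by elements of $\mathbb Z_p[C_Q]$. It therefore lies in $\mathcal O[C_Q]$.

The spherical Shalika function at $\mathrm{diag}(g,1)$ is supported on $g\in M_r(\mathcal O_q)$. Our operation multiplies it by $[\det g]^{-1}1_{\mathrm{GL}_r(\mathcal O_q)}(g)$. So the zeta integral at $q$ becomes $1$. The zeta integrals at $S$ and at infinity do not change. ∎

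**Proposition 3.2.** *There is $c_0>0$ with the following property. Let $a$ be as in (2.2) with $L_p(a)\ne0$, and let $M'\geq1$. There is a regular algebraic symplectic cuspidal $\Pi'$, unramified outside $\mathfrak n$ and satisfying (H2), such that:*

1. *$V'\equiv V$ and $V_v'^+\equiv V_v^+$ modulo $p^{M'}$, and the positive Hodge–Tate weights of $V'$ exceed $a$;*
2. *for some $\Omega\neq0$, the elements $A_Q=\Omega\,\theta_Q(V'(a))$ lie in $\mathcal O[C_Q]$ for all $Q$, and $|A_\emptyset|\ge c_0|L_p(a)|$;*
3. *$\theta(V'(a)\eta)$ is bounded.*

*Proof.* Take $m$ large and $k>a$ divisible by $(p-1)p^m$. The constants below do not depend on $a,k,m$.

Cohomology above degree $t$ is torsion. By (a), its exponent in weight $k$ is bounded in terms of that in weight $0$. So $H_0/p^m$ and $H_k/p^m$ are submodules of one module $\bar H$, and both contain $p^c\bar H$ for a constant $c$.

The $\Pi$-part of $H_0[1/p]$ with sign $(-1)^j$ at infinity is a simple module for the Hecke operators away from $p$, and it occurs once. It contains a class $\phi_\Pi$ with $\mathrm{ev}(\phi_\Pi)=L_p(a)$. After rescaling $\mu_\Pi$, this class is integral. By the density theorem there are integral Hecke operators $h,h_i$, linear forms $l_i$ on $H_0$, and classes $\phi_i$ such that, on $H_0$,
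$$h_i\phi=l_i(\phi)\phi_\Pi,\qquad h\phi=\sum l_i(\phi)\phi_i,\qquad h^2=p^{c'}h,\qquad h\phi_\Pi=p^{c'}\phi_\Pi .$$

On $H_k$ modulo torsion, $p^{-c'}h$ is idempotent modulo $p^{m-O(1)}$. So it is congruent to a true idempotent in $\mathbb Q_p[h]$. That idempotent is nonzero for large $m$: if $\phi\in H_k$ is congruent to $p^c\phi_\Pi$, then $\mathrm{ev}(h\phi)\equiv p^{c+c'}L_p(a)$.

In its image choose a primitive eigenvector for the spherical Hecke operators, and lift it to $\phi'\in H_k$. Choose $\phi_0\in H_0$ congruent to $p^c\phi'$. The class $h\phi'$ is divisible only by a bounded power of $p$. Hence some $l_i(\phi_0)$ has bounded valuation. Then
$$\phi''=p^ch_i\phi'\equiv l_i(\phi_0)\phi_\Pi$$
satisfies $|\mathrm{ev}(\phi'')|\ge c_0|L_p(a)|$. So it belongs to a symplectic $\Pi'$, and Lemma 3.1 gives (2).

Applying $\mathrm{ev}$ to Hecke translates of $\phi''$ shows that the eigenvalues of $\Pi'$ tend uniformly to those of $\Pi$ as $m\to\infty$. Since $\bar\rho$ is absolutely irreducible, $V'\equiv V$ to any desired precision.

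Let $v\mid p$. Ordinarity means that the Newton and Hodge polygons of $V'$ meet at the midpoint. This gives $V_v'^+$. The slopes on the two halves differ by more than $1$. Hence $\Pi'_v$ is irreducibly induced from the spherical ordinary constituent of its Jacquet module, and is unramified.

On inertia, $\det V_v'^+=\epsilon^{rk}\det V_v^+$. Choose $g$ as in Lemma 2.1 for $V_v^+\subset V$. Then $\wedge^rV_v'^+$ is an eigenline of $g$ whose eigenvalue is close to the simple eigenvalue $\det(g|V_v^+)$. So $V'^+_v$ is close to $V_v^+$. This proves (1).

For (3), apply Lemma 3.1 to $\Pi'\otimes\eta$, at a suitable level supported in $S$. Its $p$-adic $L$-function is nonzero at $a$, because $L(a+\frac12,\Pi'\otimes\eta)\ne0$. ∎

## 4. Eisenstein congruences

Fix $a$ and $\Pi'$ as in Proposition 3.2. Constants in this section may depend on them, but not on $Q$.

Let $\mathcal W\subset G_F$ be the closed normal subgroup generated by wild inertia at $v_0$. For a prime $w$ of $K$ that is split over $F$ and lies outside $S\cup Q$, put
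$$\lambda_Q(w)=\operatorname{tr}\big(\mathrm{Fr}_w\mid V'\oplus[\,\cdot\,]\epsilon^a\oplus[\,\cdot\,]^{-1}\epsilon^{1-a}\big)\in\mathcal O[C_Q].$$

**Proposition 4.1.** *There are a representation $\mathcal I$ of $G_{F,S}$ and a constant $C$ with the following properties.*

**(A)** *$\theta(\mathcal I)$ is bounded.*

**(B)** *Let $\tau\in G_F$ with $\epsilon(\tau)=1$, and let $\beta\ne0$. Suppose that $\tau\in G_K$ or that $\beta$ is not a root of unity. Then $\det(1-\beta\tau h\mid\mathcal I)\ne0$ for some $h\in\mathcal W$.*

**(C)** *For every $Q$ and $m$ there is a finite set $\mathcal R$ of semisimple $(2r+2)$-dimensional representations $\varrho$ of $G_{K,S\cup Q}$ such that:*

1. *For $w\mid p$, each $\varrho$ has a $G_{K_w}$-stable subspace $\varrho_w^+$ of dimension $r+1$. On inertia, $\det\varrho_w^+$ is independent of $\varrho$ and congruent to $\epsilon^a\det V_w'^+$ modulo $p^m$.*
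2. *No one-dimensional subrepresentation of $\varrho$ is a constituent of $\varrho_w^+$ for all $w\mid p$.*
3. *Let $R$ be an integral polynomial in variables indexed by the split primes $w$ above. If $R(\operatorname{tr}\varrho(\mathrm{Fr}_w))=0$ for all $\varrho\in\mathcal R$, then the coefficients of $R(\lambda_Q)\,\theta_Q(\mathcal I)/\theta_Q(V'(a))$ have size at most $C$.*

### 4.1 Holomorphic forms

A holomorphic form on $G_n$ has an expansion
$$f(Z,g)=\sum_B\hat f(B,g)\,e^{2\pi i\operatorname{tr}BZ},$$
where $B$ runs over hermitian matrices over $K$ and $g\in G_n(\mathbb A_F^{p\infty})$. We call $\hat f$ the *array* of $f$. Its entries lie in the weight representation, in which we fix a lattice. If the level is hyperspecial at $p$, the array is bounded, by the $q$-expansion principle [La1].

Hecke operators away from $p$ act on arrays through $g$. At Siegel parahoric level, the normalized operator $U$ attached to $t_p=\mathrm{diag}(p1_n,p^{-1}1_n)$ acts by
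$$\widehat{Uf}(B,g)=\hat f(p^2B,t_p^{-1}g)$$
for $p$-integral $B$. These formulas preserve integrality and do not involve the weight. Put $e=\lim U^{n!}$.

**Lemma 4.2.** *Let $f$ have weight $\kappa$ and neat principal level prime to $p$. Suppose $\hat f(B,g)$ is integral whenever $\det B=0$. For every $m$ there is a cusp form $f'$ of the same level and of weight $\kappa+k'$, with $k'\geq0$ parallel and divisible by $(p-1)p^m$, such that $\hat f'-\hat f$ is integral. One $k'$ serves for finitely many $f$.*

*Proof.* Our locally symmetric space is a union of components of a PEL Shimura variety. It has a smooth toroidal compactification over $\mathcal O$, with boundary $D$ [La1].

Each component of the special fibre of $D$ meets the fibre over a zero-dimensional cusp. The expansion of $f|_D$ there involves only singular $B$. Hence $f|_D$ is integral.

Let $\mathsf A$ lift a power of the Hasse invariant, so that its array is congruent to $1$. Subcanonical bundles have no higher direct images on the minimal compactification [La2, §8], where the Hodge line bundle is ample. So for large $i$, Serre vanishing extends $\mathsf A^{p^i}f|_D$ to an integral form $f''$. Take $f'=\mathsf A^{p^i}f-f''$. The array of $(\mathsf A^{p^i}-1)f$ is integral for large $i$. ∎

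### 4.2 The Eisenstein series

By [Mo], $\Pi'_K$ descends to a cuspidal representation $\pi$ of $G_r$ that is holomorphic at infinity and spherical at $p$ and outside $S$. Its weight is $(\kappa_i;\kappa_i)_{i\le r}$, where $\kappa_i=h_i+i-1$ and $h_1>\dots>h_r$ are the positive Hodge–Tate weights of $V'$. Append $\kappa_{r+1}=a+r$, and put $s=a-\frac12$.

Let $P\subset G_{r+1}$ be the stabilizer of an isotropic line. Its Levi subgroup is $\mathrm{GL}_{1/K}\times G_r$, and its radical $N$ is a Heisenberg group. Let $w_0$ be the Weyl element that centralizes $G_r$ and represents the open cell. For a character $\chi$ of $C_Q$, put $\chi_K=\chi\circ N_{K/F}$ and
$$I(\chi)=\mathrm{Ind}_P^{G_{r+1}}\big(\chi_K\|\cdot\|^s\boxtimes\pi\big).$$
Its components at $S$ and at infinity do not depend on $\chi$ or $Q$. Choose sections as follows.

* At infinity, take the $K$-type $\mathcal K$ of weight $(\kappa;\kappa)$ that is killed by $\mathfrak p^-$ [Ha].
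* At $p$ and outside $S\cup Q$, take the spherical section $\phi^\circ$.
* At the other places in $S$, take fixed sections supported in $Pw_0N$. They are chosen in §4.3.
* At $q\in Q$, take the section supported on $Pw_0N(\mathcal O_q)$ whose value on $w_0N(\mathcal O_q)$ is the spherical vector of $\pi_q$.

The resulting Klingen Eisenstein series $E_\chi$ converge absolutely and are holomorphic. Let $E_Q$ be the $\mathbb C[C_Q]$-valued form with components $E_\chi$. The standard Hecke operator at $w$ acts on it by $\lambda_Q(w)$.

*The singular coefficients of $E_Q$ are bounded independently of $Q$.* To see this, use $\mathrm{GL}_{r+1}(\mathcal O_{K,(p)})$ to reduce to $B=0\oplus B'$. The coefficient is then a Fourier coefficient of the constant term along $P$, which by holomorphy is the value of the section. By the Iwasawa decomposition, a nonzero value is a product of an element of $C_Q$, a $p$-adic unit, and a prime-to-$p$ translate of one of finitely many fixed cusp forms. We rescale once so that all singular coefficients are integral.

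Also $e\phi_p^\circ\ne0$. Indeed, $I(1)_p$ is irreducible, because $\pi_p$ is tempered and $s>1$. So the image of $\phi_p^\circ$ generates the Siegel Jacquet module. On that module $U$ has a unit eigenvalue, corresponding to $V'^+\oplus\epsilon^a$.

### 4.3 A Fourier–Jacobi period

Let $\omega$ be the Weil representation of $J=G_r\ltimes N$ attached to $\psi$ and $\xi$, with theta functions $\vartheta_\varphi$. For local vectors put
$$\Psi_v=\int_{N(F_v)}\phi_v(w_0n)\otimes\overline{\omega(n)\varphi_v}\,dn\ \in\ \pi_v\hat\otimes\bar\omega_v .$$
We choose the data so that each $\Psi_v$, for $v\in S\cup\infty$, is nonzero.

**At $p$ and at infinity.** At $p$ we use $e\phi_p^\circ$. The function $n\mapsto\phi_v(w_0n)$ is nonzero and integrable. So its Fourier transform along the centre of $N$ is nonzero on an open set of frequencies. At infinity these frequencies are positive, by holomorphy. Translation by $\mathrm{GL}_1(K_v)$ rescales them by norms. After a fixed translation, which at $p$ we take to come from $K^\times$, the frequency $1$ occurs. The Weyl transform is injective, so $\Psi_v\ne0$ for some $\varphi_v$. We make these translations without further mention.

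At infinity, let $\mathcal X$ be the span of the $\Psi_\infty$ for $\phi\in\mathcal K$ and $\varphi$ in the Fock space. Integration by parts turns creation operators on $\varphi$ into elements of $\mathfrak n_{\mathbb C}\cap(\mathfrak k_{\mathbb C}+\mathfrak p^-)$ acting on $\phi$. These preserve $\mathcal K$. So $\mathcal X$ is a quotient of $\mathcal K\otimes\bar\varphi^\circ$, where $\varphi^\circ$ is the Gaussian.

The space $\mathcal X$ is stable under the $\mathfrak p^-$ of $G_r$. We may therefore take $\Psi_\infty$ killed by $\mathfrak p^-$ and lying in an irreducible $K$-type. This type is $\kappa_0\otimes\nu$, where $\nu$ is a polynomial representation and $\kappa_0$ is the scalar weight $(a+r;a+r)$ minus that of the Gaussian.

**At the other places of $S$.** Since $\omega_v$ is irreducible under $N(F_v)$, sections supported in $Pw_0N$ produce every vector of $\pi_v\otimes\bar\omega_v$.

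At $v_0$, the representation $\omega$ is a twist of the Schwartz space of $F_{v_0}^{2r}$. By Rankin–Selberg theory [JPSS], every generic irreducible representation is a quotient of $\pi_{v_0}\otimes\bar\omega_{v_0}$. Let $\zeta$ be a character of $F_{v_0}^\times$ of order greater than $3^{2r+1}$ on principal units. Take $\Psi_{v_0}\ne0$ in the Bernstein component of the principal series $(\zeta^{3},\zeta^{9},\dots,\zeta^{3^{2r}})$.

**The auxiliary form.** Tensor the $\Psi_v$ with spherical vectors outside $S$. The result is a nonzero vector of $\pi\hat\otimes\bar\omega\subset L^2([G_r]\times[J])$. It is represented by the continuous function
$$\Psi(g,j)=\int_{N(F_{S\cup\infty})}\phi(w_0n)(g)\,\overline{\vartheta_\varphi(jn)}\,dn .$$
The density statement (2.1) also holds for $J$, by strong approximation for $N$. So after translating the $\Psi_v$ with $v\in S\setminus\Sigma$, we have $\Psi(1,1)\ne0$.

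Thus $g\mapsto\Psi(g,g)$ is a nonzero holomorphic form of weight $\kappa_0\otimes\nu$. It grows no faster than a theta function of weight one, whereas a nonzero constant term of this weight would grow faster. So it is cuspidal.

Let $u\neq0$ be its component in an irreducible cuspidal representation $\sigma$. Let $W_\sigma$ be the semisimple representation of $G_K$ with
$$L(W_\sigma,z)=L\big(z+a,\mathrm{BC}(\bar\sigma)\otimes\xi^{-1}\big).$$
Then $W_\sigma^c\cong W_\sigma^*(2a)$. Put $\mathcal I=\mathrm{Ind}_K^FW_\sigma$, and define
$$\mathcal P(f)=\int_{[J]}f(ng)\,\overline{\vartheta_\varphi(ng)\,u(g)}\,dn\,dg .$$

**Lemma 4.3.** *There is $c\ne0$, independent of $Q$ and $\chi$, such that*
$$\mathcal P(eE_\chi)=c\,\frac{\chi(\theta_Q(\mathcal I))}{\chi(\theta_Q(V'(a)))\;\chi(\theta_Q(V'(a)\eta))\;\chi^2(\theta_Q(\epsilon^{2a}))}.$$

*Proof.* Because of the support at $v_0$, only the open cell contributes to the restriction of $eE_\chi$ to $J$. Unfolding gives
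$$\mathcal P(eE_\chi)=\int_{N(\mathbb A_F)}l\big(\phi(w_0n),\overline{\omega(n)\varphi},\bar u\big)\,dn,\qquad l(f,\bar\varphi,\bar u)=\int_{[G_r]}f\,\overline{\vartheta_\varphi u}.$$
The places of $Q$ contribute $1$. The places of $S\cup\infty$ contribute $c=\int\Psi(g,g)\overline{u(g)}\,dg\ne0$. It remains to show that every other place contributes
$$\frac{L(s+\frac12,\bar\sigma\times\chi_K\xi^{-1})}{L(s+1,\pi\times\chi_K)\,L(2s+1,\chi^2)}.\tag{4.1}$$
This identity is known in the theory of Fourier–Jacobi models. We derive it from the doubling method. By analytic continuation we may take $\mathrm{Re}(s)$ large.

Let $I_n(\mu,s)$ be the Siegel degenerate principal series of $G_n$, and put $d(s,\mu)=\prod_{i=0}^{2r-1}L(2s+2r-i,\mu|_F\,\eta^i)$. For the spherical section $\Phi$ of $I_{2r}(\mu,s)$ and a spherical vector $f$, one has [GPSR, Li]
$$\int_{G_r}\Phi(g,1)\,\pi(g)f\,dg=\frac{L(s+\frac12,\pi\times\mu)}{d(s,\mu)}\,f.\tag{4.2}$$

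Now let $\Phi$ be the spherical section of $I_{2r+1}(\chi_K,s)$, restricted to $G_{r+1}\times G_r$. By (4.2),
$$\int_{G_r}\Phi(g,h)\,\pi(h)f\,dh=\frac{L(s+1,\pi\times\chi_K)}{d(s+\frac12,\chi_K)}\,\phi^\circ(g).$$
Substitute this, and use the invariance of $l$. Our local integral becomes
$$\frac{d(s+\frac12,\chi_K)}{L(s+1,\pi\times\chi_K)}\int_{G_r}l\big(f,\Xi(g),\overline{\sigma(g)u}\big)\,dg,\qquad \Xi(g)=\int_N\Phi(w_0ng,1)\,\overline{\omega(ng)\varphi^\circ}\,dn .$$

Let $\tilde N$ be the Heisenberg group of the doubled space, and let $\Delta\subset\tilde N$ be the diagonal Lagrangian. Then $\Delta\backslash\tilde N\cong N$. On the doubled Weil representation $\tilde\omega=\omega\otimes\bar\omega$, the inner product is a $\Delta$-invariant functional $\delta$. It transforms under the Siegel parabolic by $\xi\|\det\|^{1/2}$. Hence
$$y\mapsto\int_{\Delta\backslash\tilde N}\Phi(w_0ny)\,\overline{\delta(\tilde\omega(ny)\tilde\varphi)}\,dn$$
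lies in $I_{2r}(\chi_K\xi^{-1},s)$. As a functional of $\tilde\varphi$ it is $\tilde N(\mathcal O_v)$-invariant.

It follows that $\Xi(g)=c'\,\Phi'(g,1)\,\bar\varphi^\circ$, where $\Phi'$ is the spherical section of $I_{2r}(\chi_K\xi^{-1},s)$. The constant is an integral over the centre of $N$:
$$c'=\int_{F_v}\Phi(w_0n(t),1)\,\bar\psi(t)\,dt=L(2s+2r+1,\chi^2)^{-1}.$$
Apply (4.2) to $\bar\sigma$. The abelian factors cancel to $L(2s+1,\chi^2)^{-1}$, which gives (4.1). ∎

### 4.4 Proof of (A)

Consider Siegel Eisenstein series on $G_{2r}$ for $I_{2r}(\chi_K\xi^{-1},s)$, with the following sections.

* At infinity, take the holomorphic vector $\Phi_\infty$ of weight $\kappa_0$.
* Outside $S\cup Q$, take the spherical section.
* At $v\in S\cup Q$, take the section supported on the orbit of $C_v\times1$ and equal to $1$ on $C_v\times1$. Here $C_v=G_r(\mathcal O_v)$ for $v\in Q$, and $C_v$ is a fixed small open subgroup for $v\in S$.

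Multiply the series by $d^{S\cup Q}(s,\chi_K\xi^{-1})$ and call the result $\mathcal E_\chi$. It is invariant under a compact open subgroup of $G_r\times G_r$ that does not depend on $Q$.

Choose tube coordinates compatible with $G_r\times G_r$ in which the diagonal Lagrangian lies in the big cell. Then the sections at $S$ are supported in the big cell. So for $g\in G_r(F_{S\setminus\Sigma})^2$, each $\hat{\mathcal E}_\chi(B,g)$ is a product of local Whittaker integrals.

The archimedean integral vanishes unless $B>0$. The integrals at $S\cup\infty$ do not depend on $\chi$. The normalized unramified ones are polynomials in $\chi(v)^{\pm1}$ with integral coefficients, and are almost all $1$ [Sh, §13]. The integral at $q\in Q$ stabilizes on a compact set [Kar], so it is the value at $\chi$ of an integral element of the group ring. Thus *each fixed coefficient* $\hat{\mathcal E}_\chi(B,g)$ comes from an element of $\mathbb C[C_Q]$ that is bounded independently of $Q$.

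The module generated by $\Phi_\infty$ is $\mathrm{Sym}(\mathfrak p^+)\otimes\kappa_0$, and it is unitary. Its lowest weight vectors for $G_r\times G_r$ form $\mathrm{Sym}(M_r\oplus M_r)\otimes\kappa_0$ at each real place. So its restriction to $G_r\times1$ contains $\sigma_\infty$. Restriction of functions embeds the module in $L^1\cap L^2(G_r(F_\infty))$. Hence some derivative $X\Phi_\infty$ restricts to a nonzero element of the $\sigma_\infty$-isotypic part, and its zeta integral against $\bar\sigma_\infty$ is nonzero.

By doubling and (4.2), integrating $X\mathcal E_\chi$ against a fixed vector of $\bar\sigma$, and evaluating at a fixed point, gives a fixed nonzero multiple of $\chi(\theta_Q(\mathcal I))$. This functional depends only on a jet of fixed order along the product of the two smaller domains. Such jets lie in a fixed finite-dimensional space, filtered by spaces of modular forms. So the functional is a fixed finite linear combination of coefficients $\hat{\mathcal E}_\chi(B,g)$. This proves (A).

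### 4.5 Proof of (B)

Wild inertia at $v_0$ acts on $W_\sigma$ through $2r$ distinct characters. So $W_\sigma$ is a sum of distinct irreducibles. Let $\mathsf G$ be the product of their general linear groups. It acts on $\mathcal I=W_\sigma\oplus W_\sigma^c$ through the standard representation and its dual. The group $G_F$ normalizes $\mathsf G$, and $G_K\cap\ker\epsilon$ maps into $\mathsf G$.

Wild inertia maps into a maximal torus $\mathsf T$ of $\mathsf G$. By the choice of $\zeta$, the characters of $\mathsf T$ with exponents in $\{-1,0,1\}$ remain distinct on wild inertia. Any function $t\mapsto\det(1-XtY)$ on $\mathsf T$ is a linear combination of these characters. So if it vanishes on wild inertia, it vanishes on $\mathsf T$.

Suppose $\det(1-\beta\tau h)=0$ for all $h\in\mathcal W$. Apply the last remark to one factor at a time. The determinant then vanishes for all $h$ in the connected group $\mathsf N$ generated by the $G_F$-conjugates of $\mathsf T$.

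If $\tau\in G_K$, a generic scalar on $W_\sigma$ gives a contradiction. In general, $\mathsf N$ has maximal rank, so it has finite index in its normalizer in $\mathsf G$. Hence $\tau\mathsf N$ is a component of a linear algebraic group, and contains an element of finite order. This forces $\beta$ to be a root of unity, and (B) follows.

### 4.6 Proof of (C)

Apply Lemma 4.2 to each group ring coefficient of $E_Q$. We obtain a cuspidal $f'$ of weight $\kappa+k'$ with $\hat f'-\hat E_Q$ integral. Consider the cuspidal representations of this weight and level on which $U$ has a unit eigenvalue. Let $\mathcal R$ be the set of Galois representations attached to their base changes twisted by $\|\cdot\|^{1/2}$.

These representations are crystalline at $p$. The unit eigenvalue means that the Newton and Hodge polygons meet at the midpoint. This gives $\varrho_w^+$, with weights $h_1+k',\dots,h_r+k',a+k'$. A crystalline character is determined on inertia by its weights, so (1) follows.

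A character as in (2) would have all its Hodge–Tate weights at least $a$. Its value at $\mathrm{Fr}_w$ would then have complex absolute value at most $(Nw)^{-a}$. Unitarity bounds the Frobenius eigenvalues of $\varrho$ below by $(Nw)^{-r-1}$. This proves (2).

For (3), view $R$ as a Hecke operator. It kills $ef'$. Applying $Re$ to $\hat f'-\hat E_Q$ shows that $R(\lambda_Q)\,eE_Q$ has an integral array.

The forms $eE_Q$ are invariant under a compact open subgroup of $J(\mathbb A_F^\infty)$ that is independent of $Q$. So their Fourier–Jacobi coefficients of index one lie in a fixed finite-dimensional space. On these forms, $\mathcal P$ is therefore a fixed finite linear combination of array entries. Hence $R(\lambda_Q)\mathcal P(eE_Q)$ is bounded uniformly.

Now use Lemma 4.3 and the boundedness of $\theta(V'(a)\eta)$ and $\theta(\epsilon^{2a})$. This proves (3) and completes the proof of Proposition 4.1. ∎

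## 5. Limit primes

Fix a nonprincipal ultrafilter on $\mathbb N$. The phrase "for most $n$" and all limits in $n$ refer to it. Put $F_n=F(\mu_{p^n},(\mathcal O_{F,S}^\times)^{1/p^n})$.

A *limit prime* $\mathfrak q$ is a sequence of primes $q_n\notin S$ with $q_n$ totally split in $F_n$. For each $q_n$ we fix a Frobenius element and a generator of a pro-$p$ Sylow subgroup of inertia. The group $C_{\{q_n\}}$ has a quotient $\mathbb Z/p^n$, which we normalize so that this generator maps to $1$.

Let $\mathbf Q$ be a finite set of limit primes whose $n$-th terms are distinct. Write $Q_n$ for the set of these terms. Let $F'$ be the compositum of $K(\mu_p)$ and the field cut out by $\bar\rho$. Let $\Gamma_{Q_n}$ be the Galois group over $F$ of the maximal pro-$p$ extension of $F'$ unramified outside $S\cup Q_n$. Let $\Phi^m$ be the $m$-th iterated Frattini subgroup of its subgroup fixing $F'$.

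By class field theory, the order of $\Gamma_{Q_n}/\Phi^m$ is bounded in $n$. So the ultraproduct of these groups is finite. Let $\Gamma_{\mathbf Q}$ be the inverse limit over $m$ of these ultraproducts. The following properties are immediate from the construction.

* $\Gamma_{\mathbf Q}$ is topologically finitely generated. Every sequence in $G_F$ defines an element of it. The maps $G_{F_v}\to\Gamma_{\mathbf Q}$, for $v\in S$, are continuous.
* A finite $\Gamma_{\mathbf Q}$-module of $p$-power order is a $\Gamma_{Q_n}$-module for most $n$. Its $H^1$ is then that of $G_{F,S\cup Q_n}$.
* Each $\mathfrak q\in\mathbf Q$ gives a Frobenius element $\tau_{\mathfrak q}$ and an inertia element $\iota_{\mathfrak q}$. They commute, because $Nq_n\to1$. Killing $\iota_{\mathfrak q}$ gives $\Gamma_{\mathbf Q\setminus\mathfrak q}$.
* Each $\mathfrak q$ gives a homomorphism $\ell_{\mathfrak q}:\Gamma_{\mathbf Q}\to\mathbb Z_p$ with $\ell_{\mathfrak q}(\iota_{\mathfrak q})=1$. It vanishes on the other $\iota_{\mathfrak q'}$ and on $G_{F_v}$ for $v\in S$.
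* Let $\tau_n\in G_F$ fix $F_n$. By Chebotarev, there is a new limit prime whose Frobenius has the same limit as $(\tau_n)$ in $\Gamma_{\mathbf Q}$ and in $G_{F,S}$.

Define $\mathrm{Sel}_{\mathbf Q}$ as in §1, with $\Gamma_{\mathbf Q}$ in place of $G_{F,S}$. For a character $W$ we take $W^+=0$. Every cocycle $c$ satisfies
$$(\tau_{\mathfrak q}-1)\,c(\iota_{\mathfrak q})=(\iota_{\mathfrak q}-1)\,c(\tau_{\mathfrak q}).\tag{5.1}$$
So if $\iota_{\mathfrak q}$ acts trivially and $\tau_{\mathfrak q}-1$ is invertible, then $\mathfrak q$ can be omitted from $\mathbf Q$.

For a point $x=(x_{\mathfrak q})$ of the open unit polydisc, put $\chi_x=\prod(1+x_{\mathfrak q})^{\ell_{\mathfrak q}}$. Selmer cocycles for a twist by a power of $\chi_x$ are the solutions of a linear system over $\mathcal O[[X_{\mathfrak q}]]$, specialized at $x$. For the representations we use, the space of coboundaries has constant dimension. So the vanishing of $\mathrm{Sel}_{\mathbf Q}$ is an open condition on $x$.

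Suppose $\theta(W)$ is bounded. Map $\theta_{Q_n}(W)$ to $\mathbb C[X_{\mathfrak q}]/((1+X_{\mathfrak q})^{p^n}-1)$ and take limits of coefficients. We get a bounded power series $\Theta_{\mathbf Q}(W)$ over the metric ultrapower of $\overline{\mathbb Q}_p$, which is a complete valued field. It satisfies
$$\Theta_{\mathbf Q}(W)\big|_{X_{\mathfrak q}=0}=\det\big(1-\chi_X(\tau_{\mathfrak q})\tau_{\mathfrak q}\mid W\big)\,\Theta_{\mathbf Q\setminus\mathfrak q}(W).\tag{5.2}$$
Since $\mathcal O$ is compact, the series $A_{\mathbf Q}=\Omega\,\Theta_{\mathbf Q}(V'(a))$ has coefficients in $\mathcal O$.

## 6. A zero produces a class

**Proposition 6.1.** *Suppose $A_{\mathbf Q}(x)=0$ and $\Theta_{\mathbf Q}(\mathcal I)(x)\ne0$. Then one of the four groups*
$$\mathrm{Sel}_{\mathbf Q}\big(V'(-a)\eta^i\chi_x^{-1}\big),\qquad\mathrm{Sel}_{\mathbf Q}\big(\epsilon^{1-2a}\eta^i\chi_x^{-2}\big)\qquad(i=0,1)$$
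*is nonzero.*

*Proof.* Suppose all four vanish. Fix $m$. Constants in this proof do not depend on $m$.

For most $n$, the reduction of $\chi_x$ modulo $p^m$ is a character $\chi$ of $C_{Q_n}$. Take $\mathcal R$ from Proposition 4.1 for $(Q_n,m)$. Evaluate (C3) at $x$. For most $n$ it gives $\chi(R(\lambda_{Q_n}))\equiv0\pmod{p^m}$ for every $R$ that vanishes on $\mathcal R$.

Let $\mathbb T\subset\prod_{\mathcal R}\overline{\mathbb Q}_p$ be the $\mathcal O$-algebra generated by traces. We obtain a homomorphism $\lambda:\mathbb T\to\mathcal O/p^m$ that sends the trace to that of
$$\rho_1\oplus\rho_2\oplus\rho_3=\chi\epsilon^a\oplus V'\oplus\chi^{-1}\epsilon^{1-a}.$$
Replace $\mathbb T$ by the corresponding local factor, and put $I=\ker\lambda$. Let $\mathbb R$ be the image of $\mathbb T[G_K]$ in the product of the endomorphism algebras.

The $\bar\rho_i$ are absolutely irreducible and distinct. By [BC, Theorem 1.4.4, Proposition 1.5.1 and Theorem 1.5.5], $\mathbb R$ is a generalized matrix algebra with idempotents $e_i$ and entries $A_{ij}$, where $A_{ii}=\mathbb T$. For $\{i,j,k\}=\{1,2,3\}$ one has $A_{ij}A_{ji}\subset I$ and
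$$\mathrm{Hom}_{\mathbb T}\big(A_{ij}/A_{ik}A_{kj},\,\mathbb T/I\big)\hookrightarrow\mathrm{Ext}^1_{\mathbb R/I\mathbb R}(\rho_j,\rho_i).\tag{6.1}$$
The same holds with the maximal ideal in place of $I$. The residual Ext groups are bounded in terms of $\#\mathbf Q$. So by Nakayama's lemma the $A_{ij}$ have a bounded number of generators.

*The condition at $w\mid p$.* Put $W=\epsilon^a\oplus V'\oplus\epsilon^{1-a}$ and $W^+=\epsilon^a\oplus V'^+$. Choose $g=g_w$ by Lemma 2.1. Let $P_0^+$ and $P_0^-$ be its characteristic polynomials on $W^+$ and $W/W^+$. They are coprime.

Let $\delta=\det(g|\varrho_w^+)$, which is independent of $\varrho$. Let $\alpha_1,\dots,\alpha_{2r+2}$ be the roots of the characteristic polynomial of $g$ over $\mathbb T$. For subsets $E$ of size $r+1$, write $\alpha_E=\prod_{i\in E}\alpha_i$. Put
$$P^+(X)=\sum_E\ \prod_{E'\ne E}(\delta-\alpha_{E'})\prod_{i\in E}(X-\alpha_i).$$
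Define $P^-$ in the same way, with $i\notin E$ in the last product. Both are symmetric in the roots, so they lie in $\mathbb T[X]$.

At each $\varrho$, they are multiples of the characteristic polynomials of $g$ on $\varrho_w^+$ and $\varrho/\varrho_w^+$. Hence
$$P^+(g)\,h\,P^-(g)=0\quad\text{in }\mathbb R,\ \text{ for all }h\in G_{K_w}.\tag{6.2}$$
Moreover $\lambda(P^\pm)=DP_0^\pm$ for a constant $D\ne0$.

Consider an $\mathbb R/I\mathbb R$-extension of $\rho_1$ by $\rho_i$, and let $v$ lift a basis of $\rho_1$. By (6.2), the cocycle $h\mapsto(h-\rho_1(h))DP_0^-(g)v$ is killed by $DP_0^+(g)$. On $\rho_i/\rho_i^+$ this operator divides a fixed power of $p$. Also $P_0^-(\epsilon^a(g))\ne0$. So the local class of the extension, modulo $\rho_i^+$, is killed by a fixed power of $p$.

*Conclusion.* By Shapiro's lemma, Lemma 2.2 and our assumption, a fixed power $p^c$ kills (6.1) for $(i,j)=(2,1)$ and $(3,1)$. Thus
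$$p^cA_{21}\subset A_{23}A_{31}+IA_{21},\qquad p^cA_{31}\subset A_{32}A_{21}+IA_{31}.$$
So $\mathbb B=A_{21}\oplus A_{31}$ satisfies $p^{2c}\mathbb B\subset I\mathbb B$. Taking a determinant gives $t\in\mathrm{Ann}(\mathbb B)$ with $\lambda(t)=p^{c'}$, where $c'$ is bounded.

Put $t'=\prod_{w\mid p}e_1P_w^-(g_w)e_1\in\mathbb T$. If $t(\varrho)\ne0$, then $e_1\varrho$ is a $G_K$-stable line, and (C2) gives $t'(\varrho)=0$. Hence $tt'=0$. But $\lambda(tt')$ is the class modulo $p^m$ of a number of bounded valuation. This is impossible for large $m$. ∎

## 7. Two lemmas in Galois cohomology

Let $F^\dagger$ be the maximal pro-$p$ extension of $K(\mu_p)$. Note that $\mathcal W\subset G_{F^\dagger}$. Since $\mathrm{SL}_2(\mathbb Z_p)$ is perfect, (H3) still holds for $G_{F^\dagger}$.

Fix $z\in G_{F^\dagger}$ with $\rho(z)=-1$, of profinite order prime to $p$. Then $z$ acts as $-1$ on every $V'$ congruent to $V$.

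### 7.1 Removing the two characters

**Lemma 7.1.** *There are a pair $\mathbf Q_0=\{\mathfrak l_1,\mathfrak l_2\}$ and a homomorphism $\ell=\ell_{\mathfrak l_1}+\alpha\ell_{\mathfrak l_2}$, with $\alpha\in\mathbb Z_p$, such that:*

1. *each $\tau_{\mathfrak l_i}$ fixes $K$, acts as $-1$ on $V$ and $V'$, and has no eigenvalue $1$ on $\mathcal I$;*
2. *$\mathrm{Sel}_{\mathbf Q_0}\big(\epsilon^{1-2a}\eta^i(1+x)^{-2\ell}\big)=0$ for $i=0,1$ and all but finitely many $x$.*

*Proof.* Let $W=\epsilon^{1-2a}\eta^i$. Soulé's theorem [So] gives $H^2(G_{K,S},\mathbb Q_p(2a))=0$. So $\mathrm{Sel}_\emptyset(W)=0$ by Poitou–Tate duality.

By (B), choose $z_1\in z\mathcal W$ with no eigenvalue $1$ on $\mathcal I$. Let $\mathfrak l_1$ have Frobenius $z_1$. Write $\tau_i,\iota_i,\ell_i$ for the data at $\mathfrak l_i$. Fix $g\in G_K$ with $\epsilon(g)$ of infinite order. Let $\mathfrak l_2$ have Frobenius
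$$z_1\cdot g\iota_1g^{-1}\cdot\iota_1^{-\epsilon(g)^{1-2a}}.$$
Then (1) holds, and we have three further properties.

* Every $W$-valued cocycle on $\Gamma_{\{\mathfrak l_1\}}$ vanishes at $\tau_2$.
* $\ell_1(\tau_2)=1-\epsilon(g)^{1-2a}\ne0$.
* $\ell_2(\tau_1)\ne0$. Indeed, consider the Kummer cocycle of a generator of $\mathfrak l_1$ in $\mathcal O_{F,S}$, at each finite level. By reciprocity, $\ell_2(\tau_1)$ is a unit times its value at $\tau_2$. That value is a unit times $\epsilon(g)-\epsilon(g)^{1-2a}$.

Put $\mathrm{loc}_i(c)=(c(\iota_i),c(\tau_i))$. By the first property, $\mathrm{loc}_2\,\mathrm{Sel}_{\mathbf Q_0}(W)$ has dimension at most one. Since $\mathrm{Sel}_\emptyset(W)=0$, so does $\mathrm{loc}_1\,\mathrm{Sel}_{\{\mathfrak l_1\}}(W)$. By the other two properties, each slope $\ell(\tau_i)/\ell(\iota_i)$ is a nonconstant function of $\alpha$. Choose $\alpha\neq0$ so that $\mathrm{loc}_i(\ell)$ lies outside the corresponding subspace, for both $i$ and both $W$.

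If (2) fails, the linear system has a solution over the fraction field of $\mathcal O[[X]]$ that is not a coboundary. Saturating at $X=0$ gives a solution whose constant term $c$ is not a coboundary. Divide (5.1) by $X$ and put $X=0$. This shows that $\mathrm{loc}_i(c)$ is proportional to $\mathrm{loc}_i(\ell)$.

Hence $\mathrm{loc}_2(c)=0$, and then $\mathrm{loc}_1(c)=0$. So $c$ lies in $\mathrm{Sel}_\emptyset(W)=0$, a contradiction. ∎

### 7.2 Classes force a large slope

Put $U_i=V(-j)\eta^i$ and $d_i=\dim\mathrm{Sel}(U_i)$, so that $d_0=d$. Choose integral cocycles representing bases of $\mathrm{Sel}(U_i)$ and $\mathrm{Sel}(U_i^*(1))$, for $i=0,1$. Normalize them to vanish at $z$, and let $\mathbf c$ be the tuple of all of them.

Let $\mathcal C\subset G_{F^\dagger}$ be the closed subgroup generated by the commutators $[g,z]$, for $g\in G_F$. It acts trivially on $V$ and on every $V'$. Since $\mathbf c([g,z])=2\mathbf c(g)$, the $\mathbb Z_p$-module $\mathbf c(\mathcal C)$ contains $\mathbf c(G_F)$.

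Put $\mathsf u=\mathrm{Sym}^{2r-1}\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. Let $\nu$ be a linear form on $V$ with kernel $(\mathsf u-1)V$. The values of a nonzero cocycle span $V$, by irreducibility. So for each of the four bases $(c_k)$, the functions $\nu\circ c_k$ are linearly independent on $\mathcal C$.

Hence we can fix $g_{i,1},\dots,g_{i,d_i}\in\mathcal C$ such that the matrix $(\nu c_k(g_{i,l}))_{k,l}$ is invertible both for $U_i$ and for $U_i^*(1)$. This is possible because each determinant is a nonzero polynomial on $\mathbf c(\mathcal C)^{d_i}$. None of these choices involves $a$.

**Lemma 7.2.** *There is a constant $C_1$, depending only on these choices, such that the following holds for all large $M$. Put $\varepsilon=p^{-M}$. Let $U'$ be a representation of some $\Gamma_{\mathbf Q}$, with $G_{F_v}$-stable subspaces $U_v'^+$ for $v\mid p$. Suppose:*

* *$(U',U_v'^+)\equiv(U_i,U_{i,v}^+)$ modulo $p^M$;*
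* *$z$ acts on $U'$ as $-1$, and each $\iota_{\mathfrak q}$ acts as a scalar $1+y_{\mathfrak q}$;*
* *$\mathbf Q$ contains primes $\mathfrak q_1,\dots,\mathfrak q_{d_i}$ with $\tau_{\mathfrak q_l}\equiv\mathsf u\pmod{p^M}$ on $U_i$ and $\mathbf c(\tau_{\mathfrak q_l})=\mathbf c(g_{i,l})$;*
* *for every other $\mathfrak q\in\mathbf Q$, the operator $\tau_{\mathfrak q}-1$ is invertible on the lattice.*

*If $\mathrm{Sel}_{\mathbf Q}(U')\ne0$, then for some $l$,*
$$|y_{\mathfrak q_l}|\le C_1\,\varepsilon\,\big|\det(\tau_{\mathfrak q_l}-1\mid U')\big| .$$

*Proof.* Represent a nonzero class by a cocycle $c$ with $c(z)=0$ and $\sup|c|=1$. Modulo $p^M$ it is a cocycle for $U_i$. Since $H^0(F_v,U_i/U_{i,v}^+)=0$, the vectors that trivialize $c$ at $v\mid p$ are bounded. So $c$ satisfies the local condition for $U_i$ up to $O(\varepsilon)$.

By (5.1), $c(\iota_{\mathfrak q})=O(\varepsilon)$ at the other primes. At $\mathfrak q_l$ it gives
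$$c(\iota_{\mathfrak q_l})=\gamma_l\,v_1+O(\varepsilon),$$
where $v_1$ spans $\ker(\mathsf u-1)$ and $\gamma_l$ is a scalar.

Let $(c_k^*)$ be the basis of $\mathrm{Sel}(U_i^*(1))$. Apply global reciprocity to $c\cup c_k^*$ modulo $p^M$, on $G_{F,S\cup Q_n}$ for most $n$. The local terms are as follows.

* At $v\in S$ prime to $p$, the term is $O(\varepsilon)$, because $c_k^*$ is locally torsion.
* At $v\mid p$, it is $O(\varepsilon)$, because the local conditions are orthogonal.
* At $\mathfrak q\in\mathbf Q$, it is $\langle c(\iota_{\mathfrak q}),c_k^*(\tau_{\mathfrak q})\rangle$, up to a unit depending only on $\mathfrak q$.

The form $\langle v_1,\cdot\rangle$ is a nonzero multiple of $\nu$. So the invertibility of $(\nu c_k^*(g_{i,l}))$ gives $\gamma_l=O(\varepsilon)$. Thus $c(\iota_{\mathfrak q})=O(\varepsilon)$ for all $\mathfrak q\in\mathbf Q$.

By Lemma 2.2, applied to $\Gamma_\emptyset$, the cocycle $c$ is within $O(\varepsilon)$ of a true Selmer cocycle for $U_i$. Since $c(z)=0$, we get $c=\sum b_kc_k+O(\varepsilon)$, with $\max|b_k|$ bounded below. Hence $|\nu c(\tau_{\mathfrak q_l})|$ is bounded below for some $l$.

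The adjugate of $\tau_{\mathfrak q_l}-1$ is within $\varepsilon$ of that of $\mathsf u-1$, whose kernel is $\ker\nu$. Multiply (5.1) by this adjugate:
$$y_{\mathfrak q_l}\,\mathrm{adj}(\tau_{\mathfrak q_l}-1)\,c(\tau_{\mathfrak q_l})=\det(\tau_{\mathfrak q_l}-1)\,c(\iota_{\mathfrak q_l}).$$
The vector multiplying $y_{\mathfrak q_l}$ is bounded below, and $c(\iota_{\mathfrak q_l})=O(\varepsilon)$. ∎

## 8. Proof of Theorem A

Let $a$ be as in (2.2), with $|a-j|=\varepsilon=p^{-M}$ and $M$ large. We may assume $L_p(a)\ne0$. Put $\varepsilon'=\min(\varepsilon,c_0|L_p(a)|)$.

**Step 1: a nearly unipotent element.** Choose $\gamma\in\mathrm{SL}_2(\mathbb Z_p)$ that is not unipotent but is very close to $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. Then $\mathrm{Sym}^{2r-1}\gamma\equiv\mathsf u\pmod{p^M}$. Its eigenvalues are distinct, different from $1$, and at distance less than $\varepsilon'$ from $1$.

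Let $\kappa$ be an inertia element at a place ramified in $K$, of profinite order prime to $p$, with $\eta(\kappa)=-1$. It acts trivially on $V$ and on every $F_n$. Choose $\tau\in\kappa G_{F^\dagger}$ with $\rho(\tau)=\mathrm{Sym}^{2r-1}\gamma$. After multiplying by an element of $\mathcal C$, we have $\mathbf c(\tau)=0$.

Choose $\Pi'$ by Proposition 3.2 with $M'\ge M$. Take $M'$ so large that $\tau$ has a simple eigenvalue $\beta^{-1}$ on $V'$ with $0<|\beta-1|<\varepsilon'$. Then $\beta$ is not a root of unity. Choose $\mathcal I$ by Proposition 4.1, and choose $\mathbf Q_0$ and $\ell$ by Lemma 7.1.

**Step 2: the primes.** Restrict all power series to the characters $(1+X)^\ell$ in the $\mathbf Q_0$-variables. By (5.2) and Lemma 7.1(1), we have $\Theta_{\mathbf Q_0}(\mathcal I)(0)\ne0$ and $|A_{\mathbf Q_0}(0)|=|A_\emptyset|$.

Choose a positive integer $b$ prime to $p$, and put $x_0=\beta^{1/b}-1$. For all but finitely many $b$, the point $x_0$ is neither a zero of $\Theta_{\mathbf Q_0}(\mathcal I)$ nor an exception in Lemma 7.1(2). Fix such a $b$. Since $|x_0|<\varepsilon'\le|A_\emptyset|$,
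$$|A_{\mathbf Q_0}(x_0)|=|A_\emptyset|.\tag{8.1}$$

For $i=0,1$ and $1\le l\le d_i$, add a limit prime $\mathfrak q_{i,l}$ with Frobenius
$$g_{i,l}\,z^i\,\tau\,h_{i,l}\,\iota_{\mathfrak l_1}^{\,b}.$$
Here $h_{i,l}\in\mathcal W$ is chosen by (B) so that $\det(1-\beta\tau_{\mathfrak q_{i,l}}\mid\mathcal I)\ne0$. Call the resulting set $\mathbf Q$.

This Frobenius has $\ell=b$ and $\mathbf c=\mathbf c(g_{i,l})$. It acts as $\tau|_{V'}$ on $V'\eta^i$, and as $-\tau|_{V'}$ on $V'\eta^{1-i}$. Write $Y_{i,l}$ for the new variables, and put
$$P(X)=\det\big(1-(1+X)^b\tau\mid V'\big).$$
This has a simple zero at $x_0$.

**Step 3: the trivial zeros.** Let $\mathcal J$ be the ideal of $\mathcal O[[X,Y_{i,l}]]$ generated by $P$ and all the $Y_{i,l}$. We claim that $A_{\mathbf Q}\in\mathcal J^d$.

We argue by induction on the number of primes $\mathfrak q_{0,l}$ present. Let $s_l$ be the operator that sets $Y_{0,l}=0$. The Euler factor at $\mathfrak q_{0,l}$ lies in $\mathcal J$. So by (5.2) and induction, every nonempty product of the $s_l$ sends $A_{\mathbf Q}$ into $\mathcal J^d$. Also $\prod_l(1-s_l)A_{\mathbf Q}$ is divisible by $\prod_lY_{0,l}$. Expanding this product proves the claim.

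Now set every $Y_{i,l}$ equal to $Y$. Then
$$A_{\mathbf Q}(X,Y)=\sum_{k=0}^da_k(X,Y)\,P(X)^{d-k}\,Y^k,\qquad a_k\in\mathcal O[[X,Y]].$$
The Euler factors at the $\mathfrak q_{1,l}$ are units. So (5.2) and (8.1) give $|a_0(x_0,0)|=|A_\emptyset|$. Hence the polynomial $\sum_ka_k(x_0,0)w^{d-k}$ has a root $w$ with $|w|\le|A_\emptyset|^{-1/d}$.

As $y\to0$, the function $y^{-d}A_{\mathbf Q}(x_0+Zy,y)$ converges, uniformly for bounded $Z$, to
$$\sum_ka_k(x_0,0)\,(P'(x_0)Z)^{d-k}.$$
By continuity of roots, there are zeros $(x,y)$ of $A_{\mathbf Q}$ arbitrarily close to $(x_0,0)$ with
$$y\ne0,\qquad|P(x)|\le|y|\,|A_\emptyset|^{-1/d}.\tag{8.2}$$

**Step 4: conclusion.** At $(x_0,0)$ we have $\Theta_{\mathbf Q}(\mathcal I)\ne0$, by (5.2) and the choice of the $h_{i,l}$. The two Selmer groups of characters in Proposition 6.1 also vanish there. Indeed, each $\tau_{\mathfrak q_{i,l}}$ acts on those characters by $\pm\beta^{-2}\ne1$. So the primes $\mathfrak q_{i,l}$ can be omitted, and Lemma 7.1 applies.

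Both conditions are open, so they hold at a zero $(x,y)$ satisfying (8.2). By Proposition 6.1, the representation
$$U'=V'(-a)\eta^i\chi_{(x,y)}^{-1}$$
has $\mathrm{Sel}_{\mathbf Q}(U')\ne0$ for $i=0$ or $i=1$.

This $U'$ satisfies the hypotheses of Lemma 7.2, with $|y_{\mathfrak q_{i,l}}|=|y|$. The eigenvalues of $\tau$ on $V'$ are stable under inversion, because $\epsilon(\tau)=1$. Since $|A_\emptyset|\le1$, it follows that
$$\big|\det(\tau_{\mathfrak q_{i,l}}-1\mid U')\big|\le\max(|P(x)|,|y|)\le|y|\,|A_\emptyset|^{-1/d}.$$
Lemma 7.2 now gives $1\le C_1\varepsilon|A_\emptyset|^{-1/d}$. Therefore
$$c_0\,|L_p(a)|\le|A_\emptyset|\le C_1^d\,|a-j|^d .$$
The constants $c_0$ and $C_1$ do not depend on $a$. This is (2.2), and Theorem A follows. ∎
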